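\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}
\setenumerate[1]{label={(\arabic*)}}

\newcommand*{\C}{\mathbb{C}}
\newcommand*{\cF}{\mathcal{F}}
\newcommand*{\cG}{\mathcal{G}}
\newcommand*{\cH}{\mathcal{H}}
\newcommand*{\cL}{\mathcal{L}}
\newcommand*{\cM}{\mathcal{M}}
\newcommand*{\cR}{\mathcal{R}}
\newcommand*{\bi}{{\bar\imath}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
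\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Nuclearity of reduced free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when a reduced amalgamated free product of C*-algebras is nuclear.
This happens exactly when the factors are nuclear and a single von Neumann algebra, a free product over the second dual of the amalgam, is injective.
For a free product of two nuclear C*-algebras with states, the condition is that one state is pure or that each state is a mixture of two inequivalent pure states.
We recover and extend Ozawa's sufficient conditions, and we list all nuclear reduced graph products.
\end{abstract}

\section{Introduction}

Two subalgebras $A_1$ and $A_2$ of a C*-algebra are free with respect to a state $\varphi$ if
\[
 \varphi(a_1a_2\cdots a_n)=0
\]
whenever the letters $a_k$ lie in the kernel of $\varphi$ and come alternately from $A_1$ and $A_2$.
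Voiculescu's \emph{reduced free product} \cite{voiculescu} places any two C*-algebras with states in this position.
The states may be replaced by conditional expectations $E_i\colon A_i\to D$ onto a common subalgebra, and one then obtains the \emph{reduced amalgamated free product} $A=A_1*_DA_2$.
Examples include the reduced C*-algebras of amalgams of groups, the reduced crossed products by such groups, and the graph products of Caspers and Fima \cite{caspers-fima}.

A basic question is which approximation properties pass from the factors to $A$.
Dykema \cite{dykema} proved that exactness always does.
Nuclearity is more delicate, because it depends on the expectations.
The free product of two copies of $C(\mathbb T)$ with Haar measure is $C^*_r(\mathbb F_2)$, which is not nuclear.
The free product of two Toeplitz algebras with their vacuum states is a Cuntz--Toeplitz algebra, which is nuclear.

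The strongest positive result that we know of is due to Ozawa \cite{ozawa} (see also \cite[Section 4.8]{BO}).
He showed that a free product of two nuclear C*-algebras is nuclear if $D=\C$ and one of the states is pure, or if one of the factors contains the compact operators on its GNS module.
Hasegawa \cite{hasegawa} gave another approach to the latter result through Bass--Serre trees.
Borst, Caspers and Chen \cite{BCC} proved that a reduced graph product of nuclear C*-algebras is nuclear if all the GNS representations contain the compact operators.
These conditions are not necessary.
To our knowledge, the problem of characterizing the nuclear reduced free products has remained open even for $D=\C$.

The model for an answer is Lance's theorem \cite{lance}, by which the reduced C*-algebra of a discrete group is nuclear if and only if the group is amenable, that is, if and only if the group von Neumann algebra is injective.
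For a general C*-algebra no such test is available: $C^*_r(\mathbb F_2)$ generates an injective von Neumann algebra in each of its irreducible representations, all of which are faithful.
One has to control the whole second dual $A^{**}$, and the second dual of a free product is not the free product of the second duals.

We prove that Lance's theorem nevertheless has an exact counterpart for free products.
Let $p_i\in A_i^{**}$ be the support projection of $E_i^{**}$.
Our main result, Theorem~\ref{t:criterion}, states that $A$ is nuclear if and only if $A_1$ and $A_2$ are nuclear and the von Neumann algebra
\[
 (p_1A_1^{**}p_1)*_{D^{**}}(p_2A_2^{**}p_2)
\]
is injective.
No separability is assumed, and the expectations need not be faithful.

The proof has two steps.
In the first we treat the representations of $A$ that are induced from $A_1$ or $A_2$.
The GNS correspondence of $E_i$ has a central support in $A_i^{**}$, and this projection splits each representation of $A_i$ into two parts.
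Such support projections were used by Bilich \cite{bilich} to detect maximal representations of correspondences.
Here one part induces into the Fock representation, while inducing the other part does not change its commutant (Lemma~\ref{l:split}).

In the second step we show that the induced representations are all that matters.
The identity map of $A$ is a limit of completely positive maps which damp long words, as in the work of Haagerup \cite{haagerup}, Blanchard and Dykema \cite{blanchard-dykema}, and Ricard and Xu \cite{ricard-xu}.
We dilate these maps, viewed as maps into $A^{**}$, inside a sum of two induced representations (Proposition~\ref{p:dilation}).
They therefore extend normally to the von Neumann algebra generated there.

For an arbitrary amalgam the criterion is a reduction to von Neumann algebras.
It has to cover all actions of free groups on compact spaces, and Example~\ref{ex:crossed} shows that it cannot be tested on the irreducible representations of $D$.
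In several cases it is fully explicit.
Corollary~\ref{cor:pure} shows that nuclearity is preserved when one of the expectations is \emph{pure}, which contains both of Ozawa's theorems.
In Section~\ref{s:states} we settle the case $D=\C$.
If $m_i$ is the dimension of the commutant of the $i$-th GNS representation, then a free product of two nuclear C*-algebras is nuclear if and only if
\[
 (m_1-1)(m_2-1)\le 1
\]
(Theorem~\ref{t:states}).
Thus there is exactly one family of nuclear free products besides Ozawa's.
In Section~\ref{s:graphs} we determine the nuclear reduced graph products (Theorem~\ref{t:graph}), and in particular the nuclear free products of arbitrarily many states.

\section{Free products and induced representations}\label{s:free}

All C*-algebras, inclusions and representations are unital, and $\otimes$ between C*-algebras is the minimal tensor product.
We name a representation by its Hilbert space and write the action by juxtaposition.
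The index $i$ runs over $\{1,2\}$, and $\bi=3-i$ is the other index.

Let $D\subset A_i$ be an inclusion with a conditional expectation $E_i\colon A_i\to D$, and put $A_i^\circ=\ker E_i$.
The GNS correspondence $X_i$ is the Hilbert $D$-module obtained from $A_i$ and the inner product $\langle a,b\rangle=E_i(a^*b)$.
We write $\hat a$ for the class of $a$.
There is an orthogonal decomposition $X_i=D\oplus X_i^\circ$ of $D$-correspondences, where $X_i^\circ$ is the closure of the image of $A_i^\circ$.
As usual, we assume that $E_i$ is \emph{nondegenerate}, which means that $A_i$ acts faithfully on $X_i$.

\begin{definition}[{\cite{voiculescu}, \cite[Section 4.7]{BO}}]
The \emph{Fock module} is
\[
 \cF=D\oplus\bigoplus_{n\ge1}\ \bigoplus_{i_1\ne i_2\ne\dots\ne i_n}X_{i_1}^\circ\otimes_D\dots\otimes_DX_{i_n}^\circ .
\]
Let $\cF(i)$ be the sum of $D$ and of the summands with $i_1\ne i$.
Then $\cF\cong X_i\otimes_D\cF(i)$, so $A_i$ acts on $\cF$.
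The \emph{reduced amalgamated free product} $A=A_1*_DA_2$ is the C*-subalgebra of $\cL(\cF)$ generated by $A_1$ and $A_2$.
\end{definition}

A \emph{reduced word} is a product $a_1\cdots a_n$ with $n\ge1$, $a_k\in A_{i_k}^\circ$ and $i_k\ne i_{k+1}$.
The reduced words together with $D$ span a dense $*$-subalgebra of $A$.

\begin{construction}\label{con:ind}
Let $Y$ be a Hilbert space, or a Hilbert module, with a left action of $A_i$.
Put
\[
 \Ind_iY=Y\oplus\bigoplus_{n\ge1}\ \bigoplus_{i_1\ne\dots\ne i_n\ne i}X_{i_1}^\circ\otimes_D\dots\otimes_DX_{i_n}^\circ\otimes_DY .
\]
We give the summand $Y$ the \emph{type} $i$ and every other summand the type $i_1$.
Let $Y^{[j]}$ be the sum of the summands of type $j$.
Using $X_j=D\oplus X_j^\circ$, we obtain two identifications
\begin{equation}\label{e:ind}
 \Ind_iY\cong Y\oplus\bigl(X_i\otimes_DY^{[\bi]}\bigr),\qquad
 \Ind_iY\cong X_\bi\otimes_DY^{[i]} .
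\end{equation}
The first defines an action of $A_i$ and the second an action of $A_\bi$, and the two actions agree on $D$.
A reduced word with $i_n\ne i$ sends $\zeta\in Y$ to $\hat a_1\otimes\dots\otimes\hat a_n\otimes\zeta$, so $Y$ is cyclic.
Induction respects direct sums, and an $A_i$-linear operator $T$ between Hilbert spaces induces an intertwiner $1\otimes T$.
Finally, $\Ind_iX_i=\cF$ with its usual actions.
\end{construction}

\begin{lemma}[{cf.\ \cite{blanchard-dykema}}]\label{l:ind}
The actions of $A_1$ and $A_2$ on $\Ind_iY$ extend to an action of $A$.
There is a conditional expectation of $A$ onto $A_i$.
\end{lemma}
\begin{proof}
We have $\Ind_iY=(\Ind_iA_i)\otimes_{A_i}Y$, compatibly with both actions.
Since $A_i$ acts faithfully on $X_i$, the $*$-homomorphism
\[
 \cL(\Ind_iA_i)\to\cL(\Ind_iX_i)=\cL(\cF),\qquad T\mapsto T\otimes1,
\]
is injective.
Hence $A_1$ and $A_2$ generate a copy of $A$ on $\Ind_iA_i$, and the first claim follows.
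Compression to the summand $A_i$ is the required expectation.
\end{proof}

\begin{definition}
A \emph{ping-pong decomposition} of a representation $K$ of $A$ is an orthogonal decomposition $K=K_1\oplus K_2$ into $D$-invariant subspaces such that $A_i^\circ K_\bi\subset K_i$ for $i=1,2$.
\end{definition}

Such decompositions come from representations of the compactified Bass--Serre tree of \cite{hasegawa}.
We need only two elementary facts about them.

\begin{lemma}\label{l:pingpong}
\begin{enumerate}
\item There is a representation $K$ of $A$ which has a ping-pong decomposition and on which $A^{**}$ acts faithfully.
\item For every ping-pong decomposition, the map $\hat a\otimes\zeta\mapsto a\zeta$ is an $A_i$-linear isometry $X_i\otimes_DK_\bi\to K$.
If $L_i$ is the orthogonal complement of its range, then
\begin{equation}\label{e:K}
 K=L_i\oplus(X_i\otimes_DK_\bi),\qquad K_i=L_i\oplus(X_i^\circ\otimes_DK_\bi).
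\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $f\in\cL(\cF)$ be the projection onto $\cF(1)$.
It commutes with $D$, and $fA_1^\circ f=0$.
Since $(1-f)\cF\subset\cF(2)$, we also have $(1-f)A_2^\circ(1-f)=0$.
Let $K$ be the universal representation of the C*-algebra $\cL(\cF)$, and put $K_1=(1-f)K$ and $K_2=fK$.
The algebra $A^{**}\subset\cL(\cF)^{**}$ acts faithfully on $K$.

(2) For $a,b\in A_i$ and $\zeta,\zeta'\in K_\bi$, the vector $(a^*b-E_i(a^*b))\zeta'$ lies in $K_i$.
Thus $\langle a\zeta,b\zeta'\rangle=\langle\zeta,E_i(a^*b)\zeta'\rangle$, and the map is isometric.
It sends $D\otimes_DK_\bi$ onto $K_\bi$ and $X_i^\circ\otimes_DK_\bi$ into $K_i$, which gives \eqref{e:K}.
\end{proof}

\section{Second dual free product}\label{s:dual}

A map into a von Neumann algebra is \emph{weakly nuclear} if it is a point-w* limit of completely positive contractions that factor through matrix algebras.
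We use the following standard results (see \cite[Chapters 2, 3 and 9]{BO} and \cite[Chapter XV]{takesaki}).
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} A von Neumann algebra is injective if and only if its identity map is weakly nuclear.
A C*-algebra $B$ is nuclear if and only if $B^{**}$ is injective, if and only if the inclusion $B\to B^{**}$ is weakly nuclear.
\item\label{F2} Injectivity passes to commutants, corners, finite direct sums and ranges of conditional expectations.
Nuclearity passes to tensor products, inductive limits and ranges of conditional expectations.
\end{enumerate}
A representation of $B$ generates the summand of $B^{**}$ cut down by its central support.
Hence the representations that generate an injective von Neumann algebra are closed under multiples, subrepresentations and finite direct sums.

Let $H$ be the universal representation of $D$.
We call $\cH=\cF\otimes_DH$ the \emph{Fock representation} of $A$, and we write $M$ for the von Neumann algebra generated by $A$ on $\cH$.
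The algebras $A_1^{**}$ and $A_2^{**}$ act normally on $\cH$, their images lie in $M$, and the two actions agree on $D^{**}$.

Two projections in $A_i^{**}$ are attached to $E_i$.
The first is the central support $z_i$ of the representation $X_i\otimes_DH$.
This is the support projection of the correspondence $X_i$ in the sense of \cite{bilich}.
Every representation $H'$ of $D$ is contained in a multiple of $H$, so $z_i$ acts as the identity on $X_i\otimes_DH'$.

\begin{lemma}\label{l:split}
Let $Y$ be a representation of $A_i$.
\begin{enumerate}
\item If $z_iY=Y$, then $\Ind_iY$ is contained in a multiple of $\cH$.
\item If $z_iY=0$, then the commutant of $A$ on $\Ind_iY$ is isomorphic to the commutant of $A_i$ on $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case $Y$ is contained in a multiple of $X_i\otimes_DH$, and $\Ind_i(X_i\otimes_DH)=\cH$.

In the second case, \eqref{e:ind} shows that $1-z_i$ acts on $\Ind_iY$ as the projection onto $Y$.
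Every operator commuting with $A$ therefore commutes with this projection and restricts to an $A_i$-linear operator on $Y$.
The restriction map is a $*$-homomorphism.
It is one-to-one because $Y$ is cyclic, and it is onto because $1\otimes T$ restricts to $T$.
\end{proof}

\begin{proposition}\label{p:induced}
Suppose that $A_i$ is nuclear and that $M$ is injective.
Then $A$ generates an injective von Neumann algebra on $\Ind_iY$ for every representation $Y$ of $A_i$.
\end{proposition}
\begin{proof}
We have $\Ind_iY=\Ind_i(z_iY)\oplus\Ind_i((1-z_i)Y)$.
The first summand generates an injective algebra by Lemma~\ref{l:split}(1).
By \ref{F1} and \ref{F2}, the commutant of $A_i$ on $(1-z_i)Y$ is injective.
So the second summand also generates an injective algebra, by Lemma~\ref{l:split}(2) and \ref{F2}.
\end{proof}

The second projection is the support of the normal expectation $\tilde E_i=E_i^{**}\colon A_i^{**}\to D^{**}$.
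It is the projection $p_i$ determined by
\[
 \{x\in A_i^{**}\colon\tilde E_i(x^*x)=0\}=A_i^{**}(1-p_i).
\]
This left ideal is invariant under right multiplication by $D^{**}$, so $p_i$ commutes with $D^{**}$.
By the Schwarz inequality, $\tilde E_i(p_ixp_i)=\tilde E_i(x)$ for all $x$.

\begin{definition}\label{d:corner}
The \emph{support corner} of $E_i$ is the von Neumann algebra $N_i=p_iA_i^{**}p_i$.
We embed $D^{**}$ in $N_i$ by $d\mapsto dp_i$.
Then $\tilde E_i$ restricts to a faithful normal conditional expectation $N_i\to D^{**}$, whose kernel we denote by $N_i^\circ$.
\end{definition}

The von Neumann algebra free product $N_1*_{D^{**}}N_2$ can be recognized as follows.
Suppose that $N_1$ and $N_2$ act normally and unitally on a Hilbert space, that the actions agree on $D^{**}$, and that the space contains the $D^{**}$-representation $H$ as a cyclic subspace.
If all reduced words in $N_1^\circ$ and $N_2^\circ$ map $H$ into $H^\perp$, then $N_1$ and $N_2$ generate $N_1*_{D^{**}}N_2$.
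Indeed, these conditions determine all inner products between the vectors $y_1\cdots y_nh$, and so they identify the space with the Fock space.

\begin{proposition}\label{p:corner}
There is a projection $p\in M$ with central support $1$ such that $H\subset p\cH$ and $pMp\cong N_1*_{D^{**}}N_2$, acting on $p\cH$ as on its Fock space.
In particular, $M$ is injective if and only if $N_1*_{D^{**}}N_2$ is.
\end{proposition}
\begin{proof}
Write $\cH=H\oplus\cH_1\oplus\cH_2$, where $\cH_i$ is spanned by the tensors with $i_1=i$.
These subspaces are $D^{**}$-invariant.
The compression of $a\in A_i$ to $\cH_i^\perp=\cF(i)\otimes_DH$ is $E_i(a)$.
By normality, the compression of $x\in A_i^{**}$ is $\tilde E_i(x)$.
Therefore
\begin{equation}\label{e:rules}
 (\ker\tilde E_i)\cH_i^\perp\subset\cH_i,\qquad p_i=1\text{ on }\cH_i^\perp,\qquad(1-p_i)\cH\subset\cH_i .
\end{equation}

Let $\cG$ be the closed span of $H$ and of the vectors $y_1\cdots y_nh$, where $h\in H$ and $y_1\cdots y_n$ is a reduced word with $y_k\in N_{i_k}^\circ$.
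Such a vector lies in $\cH_{i_1}$.
It is fixed by $p_{i_1}$ because $y_1=p_{i_1}y_1$, and by the other support projection because of \eqref{e:rules}.
Thus $p_1=p_2=1$ on $\cG$.
The decomposition $N_i=D^{**}p_i+N_i^\circ$ now shows that $\cG$ is invariant under $N_1$ and $N_2$.
By the preceding discussion, these algebras generate $N_1*_{D^{**}}N_2$ on $\cG$.

Let $\cR$ be the closed span of the ranges of the operators $w(1-p_i)$, where $i=1,2$ and $w$ is a possibly empty product of elements of $N_1\cup N_2$.
The projection onto $\cR$ belongs to $M$.
The subspace $\cR$ is invariant under $N_1$ and $N_2$, and it is orthogonal to $\cG$.

Let $x_1\cdots x_n$ be a reduced word with $x_k\in A_{i_k}^\circ$, and put $y_k=p_{i_k}x_kp_{i_k}\in N_{i_k}^\circ$.
If $\eta\in\cH_{i_n}^\perp$, then \eqref{e:rules} shows that $\eta_k=x_{k+1}\cdots x_n\eta$ lies in $\cH_{i_k}^\perp$.
Hence $x_k\eta_k=y_k\eta_k+(1-p_{i_k})x_k\eta_k$.
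Applying this for $k=1,\dots,n$ in turn, we get
\begin{equation}\label{e:telescope}
 x_1\cdots x_n\eta-y_1\cdots y_n\eta\in\cR\qquad(\eta\in\cH_{i_n}^\perp).
\end{equation}
Taking $\eta\in H$ shows that $\cH=\cG\oplus\cR$.
So the projection $p$ onto $\cG$ lies in $M$.
Its central support is $1$ because $H$ is cyclic.

We claim that $px_1\cdots x_n\eta=y_1\cdots y_n\eta$ for all $\eta\in\cG$.
We have $x_n\eta=y_n\eta+\eta'$, where $y_n\eta\in\cG$ and $\eta'=(1-p_{i_n})x_n\eta\in\cR\cap\cH_{i_n}$.
This proves the claim for $n=1$.
For $n>1$ we have $\eta'\in\cH_{i_{n-1}}^\perp$, so $x_1\cdots x_{n-1}\eta'\in\cR$ by \eqref{e:telescope}, and the claim follows by induction.

The reduced words and $D$ span a w*-dense subspace of $M$.
Hence $pMp$ is the algebra generated on $\cG$ by $N_1$ and $N_2$.
The last assertion follows from \ref{F2}, since the commutant of $pMp$ on $\cG$ is $M'p\cong M'$.
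\end{proof}

\section{Nuclearity criterion}\label{s:criterion}

We now compare an arbitrary representation that has a ping-pong decomposition with the representations induced from its two restrictions.

\begin{construction}\label{con:W}
Let $K=K_1\oplus K_2$ be a representation of $A$ with a ping-pong decomposition.
Fix $0<r<1$ and put $s=\sqrt{1-r^2}$.
Restrict $K$ to $A_1$ and to $A_2$, and form the representation
\[
 V=\Ind_1K\oplus\Ind_2K
\]
of $A$.
Let $j_i\colon K\to V$ be the inclusion of the first summand of $\Ind_iK$; it is an $A_i$-linear isometry.
Let $V_i$ be the sum of all summands of type $i$ in $\Ind_1K$ and $\Ind_2K$.
Then $V=V_1\oplus V_2$, and \eqref{e:ind} gives
\begin{equation}\label{e:V}
 V=j_iK\oplus(X_i\otimes_DV_\bi),\qquad V_i=j_iK\oplus V_i^\circ,\quad\text{where }V_i^\circ=X_i^\circ\otimes_DV_\bi .
\end{equation}
In particular, $A_i^\circ V_\bi\subset V_i^\circ$.

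Let $c_i$ be the operator on $K$ that equals $1$ on $L_i$ and $s$ on $L_i^\perp$.
It is $A_i$-linear, and by \eqref{e:K} it preserves $K_1$ and $K_2$.
For a $D$-linear isometry $U\colon K_\bi\to V_\bi$, we use \eqref{e:K} and \eqref{e:V} to define
\[
 \Omega_i(U)=j_ic_i+r\bigl(0_{L_i}\oplus(1_{X_i}\otimes U)\bigr)\colon K\to V .
\]
The two terms have orthogonal ranges and $s^2+r^2=1$, so $\Omega_i(U)$ is an $A_i$-linear isometry.
It maps $K_i$ into $V_i$, and $\|\Omega_i(U)-\Omega_i(U')\|\le r\|U-U'\|$.

The pairs of $D$-linear isometries $U_i\colon K_i\to V_i$ form a complete metric space, which contains the pair $(j_1|_{K_1},j_2|_{K_2})$.
The map
\[
 (U_1,U_2)\mapsto\bigl(\Omega_1(U_2)|_{K_1},\ \Omega_2(U_1)|_{K_2}\bigr)
\]
is a strict contraction of this space.
Let $(U_1,U_2)$ be its fixed point, and put $W_i=\Omega_i(U_\bi)$.
Then $W_i\colon K\to V$ is an $A_i$-linear isometry.
If $\zeta=\zeta_1+\zeta_2$ with $\zeta_i\in K_i$, then
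\begin{equation}\label{e:W}
 W_i\zeta=U_i\zeta_i+s\,j_i\zeta_\bi+r\,U_\bi\zeta_\bi,\qquad j_i^*U_i\zeta_i=c_i\zeta_i\in K_i .
\end{equation}
\end{construction}

\begin{remark}
Suppose that $A$ is the reduced C*-algebra of a free product of groups and that $K$ is an $L^2$-space over the ends of the Bass--Serre tree.
Then $V$ is the tensor product of $K$ with the $\ell^2$-space of the vertices.
The isometry $W_i$ attaches to each end the vector $s\sum_kr^k\delta_{v_k}$, where $v_0,v_1,\dots$ is the ray from the $i$-th base vertex to that end.
Vectors of this kind are a classical way to write $r^{d(u,v)}$ as an inner product; compare \cite{pytlik-szwarc}.
The operator $c_i$ accounts for rays that stop at a vertex.
\end{remark}

\begin{lemma}\label{l:markov}
Put $\cM_i=W_iK+V_i^\circ$.
\begin{enumerate}
\item We have $W_\bi^*\eta=rW_i^*\eta$ for all $\eta\in\cM_i$.
\item We have $A_i^\circ\cM_\bi\subset\cM_i$.
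\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{e:W},
\[
 (W_\bi-rW_i)\zeta=s\,j_\bi\zeta_i+s^2U_\bi\zeta_\bi-rs\,j_i\zeta_\bi\ \in\ V_\bi+j_iK .
\]
This vector is orthogonal to $V_i^\circ$, which proves the identity for $\eta\in V_i^\circ$.
For $\eta\in W_iK$ we must show that $W_\bi^*W_i=r$.
Separating the components in $V_i$ and $V_\bi$, we compute
\begin{align*}
 \langle W_i\zeta,W_\bi\zeta'\rangle
 &=\langle U_i\zeta_i+s\,j_i\zeta_\bi,\ rU_i\zeta_i'\rangle+\langle rU_\bi\zeta_\bi,\ U_\bi\zeta_\bi'+s\,j_\bi\zeta_i'\rangle\\
 &=r\langle\zeta,\zeta'\rangle+rs\langle\zeta_\bi,c_i\zeta_i'\rangle+rs\langle c_\bi\zeta_\bi,\zeta_i'\rangle .
\end{align*}
The last two terms vanish because $K_1\perp K_2$.

(2) Since $U_i\zeta_i=W_i\zeta_i$, we have
\[
 W_\bi\zeta=U_\bi\zeta_\bi+s\,j_\bi\zeta_i+rW_i\zeta_i\in V_\bi+W_iK .
\]
Hence $\cM_\bi\subset V_\bi+W_iK$.
An element of $A_i^\circ$ maps $V_\bi$ into $V_i^\circ$ and leaves $W_iK$ invariant.
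\end{proof}

\begin{proposition}\label{p:dilation}
Let $\pi$ and $\Pi$ denote the representations of $A$ on $K$ and $V$.
If $x\in D$, or if $x$ is a reduced word, then
\[
 W_1^*\,\Pi(x)\,W_1=r^{2k}\pi(x),
\]
where $k$ is the number of letters of $x$ that come from $A_2^\circ$.
Consequently, there are normal unital completely positive maps $\Phi_r\colon\Pi(A)''\to\pi(A)''$ such that $\Phi_r(\Pi(a))\to\pi(a)$ in norm as $r\to1$, for every $a\in A$.
\end{proposition}
\begin{proof}
Since $W_1$ is an $A_1$-linear isometry, the formula holds on $A_1$, and it is enough to treat a reduced word $x=a_1\cdots a_n$ with $i_1=i_n=2$.
Then $n+1=2k$.
Put $i_0=i_{n+1}=1$.
For $\zeta\in K$, let $\eta_{n+1}=W_1\zeta$ and $\eta_l=a_l\eta_{l+1}$.
By Lemma~\ref{l:markov}(2), we have $\eta_l\in\cM_{i_l}$ for all $l$.
Lemma~\ref{l:markov}(1) and the $A_{i_l}$-linearity of $W_{i_l}^*$ give
\[
 W_{i_{l-1}}^*\eta_l=rW_{i_l}^*\eta_l=r\,a_lW_{i_l}^*\eta_{l+1}\qquad(1\le l\le n).
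\]
Also $W_{i_n}^*\eta_{n+1}=W_2^*W_1\zeta=r\zeta$.
Together these equations say that $W_1^*xW_1\zeta=r^{n+1}x\zeta$.

The representation $\Pi$ does not depend on $r$.
The normal map $\Phi_r(T)=W_1^*TW_1$ sends a w*-dense subspace of $\Pi(A)''$ into $\pi(A)$, so its range lies in $\pi(A)''$.
The convergence holds on the span of $D$ and the reduced words.
It extends to $A$ because all the maps are contractive.
\end{proof}

\begin{theorem}\label{t:criterion}
The following are equivalent for a reduced amalgamated free product $A=A_1*_DA_2$:
\begin{enumerate}
\item $A$ is nuclear;
\item $A_1$ and $A_2$ are nuclear, and $A$ generates an injective von Neumann algebra in the Fock representation $\cF\otimes_DH$;
\item $A_1$ and $A_2$ are nuclear, and the free product $N_1*_{D^{**}}N_2$ of the support corners is injective.
\end{enumerate}
\end{theorem}
\begin{proof}
Conditions (2) and (3) are equivalent by Proposition~\ref{p:corner}.
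If $A$ is nuclear, then so are the factors, by Lemma~\ref{l:ind}, and $M$ is a summand of the injective algebra $A^{**}$.
Thus (1) implies (2).

Assume (2).
Take $K$ as in Lemma~\ref{l:pingpong}(1), so that $\pi(A)''=A^{**}$, and apply Construction~\ref{con:W}.
By Proposition~\ref{p:induced}, both summands of $V$ generate injective von Neumann algebras.
Hence $\Pi(A)''$ is injective, and its identity map is weakly nuclear.
Since $\Phi_r$ is normal, the map $\Phi_r\circ\Pi\colon A\to A^{**}$ is weakly nuclear as well.
By Proposition~\ref{p:dilation}, these maps converge pointwise to the inclusion $A\to A^{**}$.
So the inclusion is weakly nuclear, and $A$ is nuclear by \ref{F1}.
\end{proof}

The Fock module $\cF_I$ and the reduced free product $A_I$ are defined in the same way for any family $(A_i,E_i)_{i\in I}$ over $D$.
The construction is associative \cite{voiculescu}.

\begin{corollary}\label{cor:family}
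The C*-algebra $A_I$ is nuclear if and only if every $A_i$ is nuclear and the von Neumann algebra $M_I$ generated by $A_I$ on $\cF_I\otimes_DH$ is injective.
\end{corollary}
\begin{proof}
Necessity follows from associativity and Theorem~\ref{t:criterion}.
For the converse, let $J\subset I$ be finite.
As a representation of $A_J$, the space $\cF_I\otimes_DH$ has the form $\cF_J\otimes_DH'$, where $H'$ is a representation of $D$ containing $H$.
It is therefore quasi-equivalent to $\cF_J\otimes_DH$, and $M_J$ embeds in $M_I$.
Compression to $\cF_J\otimes_DH$ annihilates each reduced word that has a letter from outside $J$, so it defines a conditional expectation $M_I\to M_J$.
Thus $M_J$ is injective.
By Theorem~\ref{t:criterion} and induction on $|J|$, each $A_J$ is nuclear, and $A_I$ is the inductive limit of these algebras.
\end{proof}

\begin{example}\label{ex:crossed}
The universal representation $H$ cannot be replaced by the sum of all irreducible representations of $D$.
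Let $G$ be a compact group containing $\mathbb F_2$, which acts on $G$ by left translation.
The algebra $A=C(G)\rtimes_r\mathbb F_2$ is the free product over $D=C(G)$ of two nuclear crossed products by $\mathbb Z$.
The action is free, so each character of $D$ induces an irreducible representation of $A$ on $\ell^2(\mathbb F_2)$.
The sum of these representations generates a von Neumann algebra of type I.
However, Haar measure gives a conditional expectation $A\to C^*_r(\mathbb F_2)$, so $A$ is not nuclear.
\end{example}

We call the expectation $E_i$ \emph{pure} if $N_i=D^{**}p_i$.

\begin{lemma}\label{l:pure}
The expectation $E_1$ is pure in each of the following cases:
\begin{enumerate}
\item $A_1\subset\cL(X_1)$ contains the projection of $X_1$ onto $D$;
\item $A_1=B\otimes D$ and $E_1=\varphi\otimes\id$, where $\varphi$ is a pure state on $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
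It suffices to find a projection $q\in A_1^{**}$ such that $\tilde E_1(q)=1$ and $qaq=E_1(a)q$ for all $a\in A_1$.
Indeed, we then have $p_1\le q$ and $p_1ap_1=E_1(a)p_1$, and $A_1$ is w*-dense in $A_1^{**}$.
In the first case, let $q$ be the given projection.
In the second case, let $q\in B^{**}\subset A_1^{**}$ be the support of $\varphi$.
It commutes with $D$, and $qbq=\varphi(b)q$ for $b\in B$ because $\varphi$ is pure.
\end{proof}

\begin{corollary}\label{cor:pure}
If $E_1$ is pure, then $A_1*_DA_2$ is nuclear if and only if $A_1$ and $A_2$ are nuclear.
\end{corollary}
\begin{proof}
In this case $N_1*_{D^{**}}N_2=N_2$ is a corner of $A_2^{**}$, so it is injective when $A_2$ is nuclear.
\end{proof}

By Lemma~\ref{l:pure}, the corollary contains both results of Ozawa \cite{ozawa} quoted in the introduction.

\section{Free products of states}\label{s:states}

We now let $D=\C$, so that the expectations are states $\varphi_i$ with faithful GNS representations.
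For a state $\varphi$ on a C*-algebra $B$, put
\[
 m(\varphi)=\dim\pi_\varphi(B)'\in\{1,2,\dots,\infty\}.
\]
Thus $m(\varphi)=1$ if and only if $\varphi$ is pure.
Likewise, $m(\varphi)=2$ if and only if $\pi_\varphi$ is a sum of two inequivalent irreducible representations, that is, $\varphi$ is a proper convex combination of two inequivalent pure states.

\begin{lemma}\label{l:dim}
We have $\dim N_i=m(\varphi_i)$.
If neither $\varphi_1$ nor $\varphi_2$ is pure, then the free product state $\varphi$ on $A$ satisfies $m(\varphi)\ge3$.
\end{lemma}
\begin{proof}
The algebra $N_i$ acts on $p_iX_i$ with a cyclic and separating vector, and its commutant there is isomorphic to $\pi_{\varphi_i}(A_i)'$.
By Tomita's theorem, a von Neumann algebra with such a vector is anti-isomorphic to its commutant.
This proves the first claim.

The GNS representation of $\varphi$ is $\cH$.
By Proposition~\ref{p:corner}, $M'$ is isomorphic to the commutant of $N_1*N_2$ on its Fock space.
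A free product of faithful normal states is faithful \cite{voiculescu}, so $m(\varphi)=\dim(N_1*N_2)$ by the same argument.
If $y_i\in N_i^\circ$ are nonzero, then $1$, $y_1$ and $y_2$ are linearly independent.
\end{proof}

We need one result on free products of von Neumann algebras, due to Ueda \cite[Theorem 4.1]{ueda}.
Let $Q_1$ and $Q_2$ be von Neumann algebras with separable preduals and faithful normal states.
Suppose that both have dimension at least $2$ and that one has dimension at least $3$.
Then $Q_1*Q_2$ has a direct summand which is a full factor of type $\mathrm{II}_1$ or $\mathrm{III}$.
In particular, $Q_1*Q_2$ is not injective.

\begin{theorem}\label{t:states}
The reduced free product $(A_1,\varphi_1)*(A_2,\varphi_2)$ is nuclear if and only if $A_1$ and $A_2$ are nuclear and one of the following holds:
\begin{enumerate}
\item at least one of the states is pure;
\item each of the states is a proper convex combination of two inequivalent pure states.
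\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem~\ref{t:criterion}, we may assume that both factors are nuclear, and we must decide when $N_1*N_2$ is injective.
Case (1) is covered by Corollary~\ref{cor:pure}.
In case (2), Lemma~\ref{l:dim} gives $N_1\cong N_2\cong\C^2$.
Then $N_1*N_2$ is generated by two projections, so it is of type I and hence injective.

In the remaining case both $N_i$ have dimension at least $2$, and one has dimension at least $3$.
Choose a subspace of $N_i$ of dimension $\min(\dim N_i,3)$.
Let $Q_i$ be the von Neumann subalgebra generated by its orbit under the modular group of $\varphi_i$.
This algebra is countably generated and has a faithful normal state, so its predual is separable.
By Takesaki's theorem \cite[Theorem IX.4.2]{takesaki}, it is the range of a state-preserving conditional expectation on $N_i$.
The free product of the two expectations \cite{blanchard-dykema} is a conditional expectation of $N_1*N_2$ onto $Q_1*Q_2$.
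The latter algebra is not injective by Ueda's theorem, so neither is $N_1*N_2$.
\end{proof}

With the convention $0\cdot\infty=0$, the condition on the states reads $(m(\varphi_1)-1)(m(\varphi_2)-1)\le1$.
The free product $G_1*G_2$ of two groups is amenable under the same condition, with the orders of the groups in place of $m(\varphi_i)$.

\begin{example}
Let $B$ be the CAR algebra, let $\omega_1\ne\omega_2$ be pure states on $B$, and put $\varphi=\frac12(\omega_1+\omega_2)$.
If $\omega_1$ and $\omega_2$ are inequivalent, then $m(\varphi)=2$ and $(B,\varphi)*(B,\varphi)$ is nuclear, although $\varphi$ is not pure and $\pi_\varphi(B)$ contains no nonzero compact operator.
If they are equivalent, then $\pi_\varphi(B)'\cong M_2(\C)$ and the free product is not nuclear.
\end{example}

\section{Graph products}\label{s:graphs}

Let $\Gamma$ be a simple graph.
For each vertex $v$, let $A_v$ be a C*-algebra with a state $\varphi_v$ whose GNS representation is faithful.
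The \emph{reduced graph product} $A_\Gamma$ of Caspers and Fima \cite{caspers-fima} is generated by copies of the algebras $A_v$, and it carries a state with faithful GNS representation.
Adjacent vertices give commuting algebras, and a graph without edges gives the reduced free product.
We put $A_\emptyset=\C$.
We use two results of \cite{caspers-fima}.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} If $\Lambda$ is an induced subgraph, then the algebras $A_v$ with $v\in\Lambda$ generate a copy of $A_\Lambda$, and there is a state-preserving conditional expectation $A_\Gamma\to A_\Lambda$.
\item\label{G2} If $\Lambda$ is the subgraph induced on the neighbours of a vertex $v$, then
\[
 A_\Gamma\cong(A_v\otimes A_\Lambda)*_{A_\Lambda}A_{\Gamma\setminus v},
\]
where the expectations are $\varphi_v\otimes\id$ and the one from \ref{G1}.
\end{enumerate}
We call a vertex $v$ \emph{mixed} if $\varphi_v$ is not pure.

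\begin{theorem}\label{t:graph}
The reduced graph product $A_\Gamma$ is nuclear if and only if the following conditions hold:
\begin{enumerate}
\item every $A_v$ is nuclear;
\item every mixed vertex is adjacent to all other mixed vertices, with at most one exception;
\item if two distinct mixed vertices $u$ and $v$ are not adjacent, then $m(\varphi_u)=m(\varphi_v)=2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $A_\Gamma$ is nuclear.
By \ref{G1}, so is $A_\Lambda$ for every induced subgraph $\Lambda$.
This gives (1), and together with Theorem~\ref{t:states} it gives (3).
If (2) fails, then there are distinct mixed vertices $u,v,w$ such that $u$ is adjacent to neither $v$ nor $w$.
By \ref{G2}, we have $A_{\{u,v,w\}}=A_u*A_{\{v,w\}}$.
Let $\psi$ be the state on $A_{\{v,w\}}$.
If $v$ and $w$ are adjacent, then $\psi=\varphi_v\otimes\varphi_w$ and $m(\psi)\ge4$.
If they are not, then $m(\psi)\ge3$ by Lemma~\ref{l:dim}.
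In both cases $A_{\{u,v,w\}}$ is not nuclear by Theorem~\ref{t:states}, which is a contradiction.

Conversely, assume (1)--(3).
These conditions pass to induced subgraphs, and $A_\Gamma$ is the inductive limit of the algebras of the finite ones.
We may therefore assume that $\Gamma$ is finite and nonempty, and argue by induction on the number of vertices.

Suppose first that some $\varphi_v$ is pure.
Both factors in \ref{G2} are nuclear by the induction hypothesis, and the expectation $\varphi_v\otimes\id$ is pure by Lemma~\ref{l:pure}.
So $A_\Gamma$ is nuclear by Corollary~\ref{cor:pure}.

Suppose now that all vertices are mixed, and fix a vertex $v$.
If $v$ is adjacent to all other vertices, then $A_\Gamma=A_v\otimes A_{\Gamma\setminus v}$ is nuclear.
Otherwise, by (2), there is exactly one vertex $w\ne v$ that is not adjacent to $v$, and both $v$ and $w$ are adjacent to every vertex of $\Lambda=\Gamma\setminus\{v,w\}$.
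Then \ref{G2} gives
\[
 A_\Gamma\cong(A_v\otimes A_\Lambda)*_{A_\Lambda}(A_w\otimes A_\Lambda)\cong(A_v*A_w)\otimes A_\Lambda .
\]
The second isomorphism holds because the Fock module is the exterior tensor product of the Fock space of $A_v*A_w$ with $A_\Lambda$.
The algebra $A_v*A_w$ is nuclear by (3) and Theorem~\ref{t:states}, and $A_\Lambda$ is nuclear by the induction hypothesis.
\end{proof}

In particular, a graph product of nuclear C*-algebras with pure states is always nuclear.
This removes the hypothesis on compact operators from the theorem of Borst, Caspers and Chen \cite{BCC}.
For a graph without edges we obtain the following.

\begin{corollary}
The reduced free product of an arbitrary family $(A_i,\varphi_i)_{i\in I}$ is nuclear if and only if all $A_i$ are nuclear and either at most one of the states is not pure, or exactly two are not pure and each of these two is a proper convex combination of two inequivalent pure states. \qed
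\end{corollary}

\end{document}
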